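\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\def\nin{\noindent}
\def\ms{\medskip}
\def\C{{\mathbf C}}
\def\R{{\mathbf R}}
\def\Q{{\mathbf Q}}
\def\Z{{\mathbf Z}}
\def\a{\alpha}
\def\g{\gamma}
\def\pr{{\rm pr}}
\def\vol{{\rm vol}}
\def\Sym{{\rm Sym}}

\begin{document}
\title[The Hodge conjecture for two-cycles]{The Hodge conjecture for two-cycles on Calabi--Yau fibrations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Hodge conjecture for cycles of dimension two on every smooth projective fivefold fibered in Calabi--Yau threefolds with two moduli, or in K3 surfaces with three moduli. More generally, for a fibration of this kind with $d$-dimensional fibers and $v$ moduli, the homology of degree $j<v+d$ is generated, modulo that of the base, by subvarieties of dimension $j-1$. This is predicted by the generalized Hodge conjecture, and the range is sharp. It follows that every admissible normal function on a family of Calabi--Yau threefolds with at least two moduli is induced by an absolute Hodge class. Nothing is assumed about the singular fibers or the monodromy.
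\end{abstract}

\maketitle

\section*{Introduction}

\nin
Let $f:X\to S$ be a surjective morphism of smooth connected complex projective varieties. Suppose that its general fiber is a K3 surface or a Calabi--Yau threefold, by which we mean a connected threefold with trivial canonical bundle and $h^{1,0}=h^{2,0}=0$. Put $n=\dim X$, let $d\in\{2,3\}$ be the relative dimension, and let $v$ be the number of moduli, i.e.\ the generic rank of the Kodaira--Spencer map. Homology and cohomology have rational coefficients unless otherwise indicated.

If $d=3$, a Hodge class $\zeta\in H^4(X)$ vanishing on the general fiber determines, up to a multiple, a normal function. The method of Poincar\'e and Lefschetz would now invert the Abel--Jacobi map fiber by fiber, as in [Zu]. This is impossible here because $h^{3,0}\ne0$. Green and Griffiths proposed to aim instead at the dual statement, that a primitive Hodge class has nonzero intersection number with some algebraic cycle, and to look for that cycle at a singularity of a normal function, see [GG], [BFNP]. The N\'eron models of Green--Griffiths--Kerr [GGK], Saito--Schnell [SS] and Schnell [Sch] describe the boundary behavior relevant to this program, but they do not produce cycles. We prove the dual statement for Calabi--Yau fibrations with enough moduli, finding the cycles over Noether--Lefschetz loci.

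\ms\nin
{\bf Theorem~1.} {\it Assume $v+d\ge5$. If the Hodge classes in $H_4(S)$ are algebraic, for instance if $\dim S\le3$, then every Hodge class in $H_4(X)=H^{2n-4}(X)$ is algebraic.}

\ms
Let $G_j(X)$ be the quotient of $H_j(X)$ by the classes supported on closed algebraic subsets of dimension $<j$. The generalized Hodge conjecture for $H^{2n-j}(X)$ in coniveau $n-j+1$ says that the dual of $G_j(X)$ is the smallest Hodge substructure of $H^j(X)$ whose complexification contains $H^{j,0}(X)$.

\ms\nin
{\bf Theorem~2.} {\it For $3\le j<v+d$, the map $f_*:G_j(X)\to G_j(S)$ is an isomorphism. In particular, the above case of the generalized Hodge conjecture holds for $X$ if and only if it holds for $S$, and it holds whenever $\dim S<j<v+d$.}

\ms
The upper bound on $j$ cannot be improved, see Remark~3.1. For the classes of degree four themselves we obtain the following. Motivated classes are understood in the sense of Andr\'e [An]; they are absolute Hodge.

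\ms\nin
{\bf Theorem~3.} {\it Assume $v+d\ge5$. Then every Hodge class in $H^4(X)$ is the sum of a motivated class and the pull-back of a Hodge class on $S$. Suppose moreover that $d=3$, and let $\nu$ be an admissible normal function for the intermediate Jacobians of $f$ over a Zariski open subset $S^*\subset S$. Then its class $[\nu]\in H^1(S^*,R^3f_*\Q(2))$ is induced by a motivated class $\zeta\in H^4(X)$. If $[\nu]\ne0$, one can choose $\zeta$ to have nonzero degree on some algebraic surface in $X$.}

\ms
Combining Theorems~1 and 2 we get

\ms\nin
{\bf Corollary.} {\it If $X$ is a fivefold fibered in Calabi--Yau threefolds with $v=2$, the generalized Hodge conjecture holds for $H^i(X)$ for all $i>5$. If $X$ is a fivefold fibered in K3 surfaces with $v=3$, it holds for $H^6(X)$.}

\ms
In fact, $H^6(X)$ has coniveau $2$ by Theorem~2, and its Hodge classes are algebraic by Theorem~1. In the first case Theorem~2 also shows that $H^7(X)$ has coniveau $3$, and the higher degrees follow from the Lefschetz theorems.

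For an example, take a family of quintic threefolds over a surface with two independent moduli, make any generically finite base change, and let $X$ be any smooth projective model. Base changes create Hodge classes, such as those attached to differences of lines, and there is no classification of the classes arising in this way. After a suitable base change $X$ carries holomorphic $5$-forms, so its Chow groups are as large as possible. The Corollary applies to all these fivefolds. We do not prove that their Hodge classes of degree four are algebraic; this becomes equivalent to a case of the standard conjectures, see Remark~3.2.

Here is the idea for such a fivefold. The surfaces of large degree in the fibers form a family whose Noether--Lefschetz loci have expected dimension two. Each such locus $Z$ carries a family of one-cycles, which transforms $\zeta$ into a divisor class on $Z$. If $\zeta$ is orthogonal to all algebraic surfaces, these divisor classes are zero. A divisor class vanishes on a Zariski open set in any case, so no infinitesimal computation can refute this. We compute instead the {\it average self-intersection} of these classes over all $Z$. It is a nonzero multiple of $\zeta^2\cdot\theta$ for a big divisor class $\theta$ on $X$, and the Hodge--Riemann relations force $\zeta=0$.

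Earlier results on fibered varieties use fibers with small Chow groups, or hypotheses on the Hodge classes in the Leray spectral sequence, see [BS], [Vi], [Ar2]. The recent preprints [FF], [OA] concern abelian varieties, products of K3 surfaces and varieties of Kummer type, and are not used here. Noether--Lefschetz loci of surfaces in a Calabi--Yau threefold were introduced as a source of one-cycles by Voisin [V1], [V2]. Their equidistribution on compact sets is due to Tayou and Tholozan [TT]. They conjecture it on quasi-projective bases, where [Ta] treats variations of K3 type over curves, and we prove the version with coefficients that we need. The averaging is modeled on the Lefschetz property for Hecke translates [Ve] and on special cycles with coefficients [FM]. Our use of reduction theory follows [BGST], and our use of the Ax--Schanuel theorem follows Khelifa and Urbanik [KU]; see also [Ma].

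Section~1 contains the facts we need on classes vanishing on small subvarieties and on degenerations of weight two. Section~2 carries out the averaging and proves the theorems. Section~3 discusses the limits of the method.

\section{Preliminaries}

\nin
{\bf 1.1.~The subspace $K^j$.}
Let $X$ be a smooth connected projective variety of dimension $n\ge j$, with a very ample class $h$. Let $K^j(X)\subset H^j(X)$ consist of the classes whose pull-back to every smooth projective variety of dimension $<j$ is zero. It is a Hodge substructure. By [D1], 8.2.7, its elements vanish on every closed algebraic subset of dimension $<j$, so $K^j(X)$ is the dual of $G_j(X)$. An algebraic correspondence $H^j(X)\to H^j(X')$ maps $K^j(X)$ into $K^j(X')$, since its composition with the pull-back to a smooth projective $W$ is given by a cycle of dimension $\dim W$.

Let $\a\in K^j(X)_{\C}$ be of type $(s,j-s)$. For a real $j$-cycle $E$, or a class in $H_{2j}(X,\R)$, put
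$$q_{\a}(E)=i^{2s-j}(-1)^{j(j-1)/2}\int_E\a\cup\bar\a.$$
The pull-back of $\a$ to a smooth projective variety of dimension $j$ vanishes on a hyperplane section, so it is primitive. The Hodge--Riemann relations and the weak Lefschetz theorem therefore give
$$q_{\a}(E)\ge0\ \text{ for effective }E,\qquad q_{\a}(h^{n-j})>0\ \text{ if }\a\ne0.\leqno(1.1.1)$$
Moreover, $q_{\a}(E)=0$ implies $\a|_E=0$ when $E$ is a smooth subvariety. We will also use:
$$\text{A class in $K^j(X)$ vanishing on a dense Zariski open set is zero.}\leqno(1.1.2)$$
Such classes form a Hodge substructure, and they are sums of Gysin images from resolutions of divisors ([D1], 8.2.8). For an element $\a$ of pure type, the projection formula expresses $q_{\a}(h^{n-j})$ through restrictions of $\bar\a$ to varieties of dimension $j-1$. Hence $q_{\a}(h^{n-j})=0$ and $\a=0$.

\ms\nin
{\bf 1.2.~Families of surfaces.}
Let $Y$ be a smooth connected projective variety, and $\iota:Y^*\hookrightarrow Y$ the complement of a divisor with simple normal crossings. Let $\Sigma\subset Y\times X$ be a closed subscheme, flat over $Y$, whose fibers over $Y^*$ are smooth connected surfaces of geometric genus $p\ge1$. Denote the projections by $\pi:\Sigma\to Y$ and $\pr:\Sigma\to X$. We assume
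$$\dim Y=p+k\quad\text{with }k\ge1,\qquad\text{and put}\quad j=k+2.$$
The correspondence $\Sigma$ acts by $\Sigma_*$ on homology and by $\Sigma^*$ on cohomology. Since $\pi$ is flat, $\Sigma_*$ takes effective $k$-cycles on $Y$ to effective $j$-cycles on $X$.

Let $V_{\Z}$ be the $h$-primitive part of $R^2\pi_*\Z(1)/{\rm torsion}$ on $Y^*$, let $r$ be its rank, and let $Q$ be minus the intersection form. The Hodge types are $(1,-1)$, $(0,0)$, $(-1,1)$. At each point we have $V_{\R}=V^+\oplus V^-$, where $V^+$ consists of the real vectors of type $(0,0)$ and $V^-$ is its orthogonal complement, of dimension $2p$. The Hodge metric is $\|\g\|^2=Q(\g^+,\g^+)-Q(\g^-,\g^-)$. We assume that $V^+\ne0$ and that the local monodromies are unipotent.

If $\mathcal A^{\bullet}_Y$ is the complex of smooth forms on $Y$, then $\mathcal A^{\bullet}_Y\otimes_{\C}\iota_*V_{\C}$ is a fine resolution of $\iota_*V_{\C}$. Its sections are locally finite sums of smooth forms on $Y$ times monodromy invariant vectors.

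\ms\nin
{\bf Lemma~1.3.} {\it For $\a\in K^j(X)_{\C}$ there is a closed section $a$ of $\mathcal A^k_Y\otimes\iota_*V_{\C}$ with the following properties.

{\rm(i)} The smooth form $-Q(a,\bar a)$ represents $\Sigma^*(\a\cup\bar\a)\in H^{2k}(Y,\C)$.

{\rm(ii)} Let $g:Z\to Y$ be a morphism from a smooth connected projective variety of dimension $k$. Let $\g$ be a flat rational section of $g^*V$ of type $(0,0)$ over a nonempty Zariski open subset of $g^{-1}(Y^*)$. Then $Q(\g,g^*a)$ extends to an exact smooth form on $Z$.}

\ms\nin
{\it Proof.}
Put $G=\tau_{\ge3}R\pi_*\C$. As in [Ar1], there is a closed algebraic subset $B\subset Y$ of dimension $<k$ such that $H^j(Y,G)\to H^j(B,G)$ is injective. To see this, pull back to an affine space bundle over $Y$ with affine total space. On any affine variety $Y'$, Beilinson's basic lemma [No] gives a closed subset $B'$ of smaller dimension with $H^i(Y',B';\mathcal H^mG)=0$ for all $m$ and all $i<\dim Y'$. If $\dim Y'\ge k$, this implies $H^j(Y',B';G)=0$. We iterate, and let $B$ be the closure of the image in $Y$.

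Since $\dim\pi^{-1}(B)<j$, the class $\a$ vanishes on $\pi^{-1}(B)$. So $\pr^*\a$ lifts to $H^j(Y,\tau_{\le2}R\pi_*\C)$. Let $a'\in H^k(Y,R^2\pi_*\C)$ be the image of a lift. By the morphism $R^2\pi_*\C\to\iota_*V_{\C}\oplus\C h$, it gives a class $a_0\in H^k(Y,\C)$ and a class in $H^k(Y,\iota_*V_{\C})$. Let $a$ represent the latter. Below we use that a morphism from a sheaf to the constant sheaf on a manifold is determined by its restriction to a dense open set.

In (ii), the form extends smoothly because the pairing of $\g$ with a local section of $\iota_*V_{\C}$ is constant. Exactness may be checked on a generically finite cover of $Z$. By the Lefschetz $(1,1)$ theorem we may then assume that $\g$ is a rational combination of classes of families of curves in the surfaces $\Sigma_{g(z)}$. Let $b:E\to Z$ be a smooth projective model of one such family, mapping to $\Sigma$. The composition with the Gysin morphism
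$$g^{-1}\tau_{\le2}R\pi_*\C\to Rb_*\C\to\C_Z[-2]$$
factors, for degree reasons, through a morphism $g^{-1}R^2\pi_*\C\to\C_Z$. Generically this is integration over the curve. So the pairing of $g^*a'$ with the class of the curve is $b_*(\a|_E)$, which vanishes since $\dim E=j-1$. This proves (ii).

The same argument, with $h$ in place of $\g$ and $Z$ a general complete intersection in $Y$, gives $a_0|_Z=0$. Hence $a_0=0$ by the weak Lefschetz theorem. Finally, cup product and the Gysin morphism for a resolution of $\Sigma$ give
$$\tau_{\le2}R\pi_*\C\otimes\tau_{\le2}R\pi_*\C\to\C_Y[-4].$$
It factors through a pairing on $R^2\pi_*\C$, which is the intersection form over $Y^*$. As $a_0=0$, this proves (i).

\ms\nin
{\bf 1.4.~Behavior at the boundary.}
Take a small relatively compact coordinate polydisk in $Y$ on which the boundary is $t_1\cdots t_l=0$. For $\mu\le l$ write $t_{\mu}=e^{2\pi iz_{\mu}}$ with $z_{\mu}=x_{\mu}+iy_{\mu}$ and $0\le x_{\mu}<1$. This trivializes $V$. After permuting the coordinates, it suffices to consider the sector
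$$y_1\ge\dots\ge y_l\ge y_{l+1}:=1.$$
Let $N_{\mu}$ be the monodromy logarithms, and let $W^{(\mu)}$ be the weight filtration of $N_1+\dots+N_{\mu}$, centered at $0$. The letter $C$ denotes constants depending only on the variation and the polydisk. We use three known results.

\ms
(a) The Hodge filtration is $F_t=\exp(\sum z_{\mu}N_{\mu})F'_t$, where $F'_t$ is holomorphic near the closed polydisk (the nilpotent orbit theorem [Sc]).

(b) There are a basis $u_1,\dots,u_r$ of $V_{\Q}$ and integers $\kappa_{i\mu}\in[-2,2]$ such that $W^{(\mu)}_m$ is spanned by the $u_i$ with $\kappa_{i\mu}\le m$. On the sector, $\|\sum\g_iu_i\|^2$ is bounded above and below by constant multiples of
$$\sum_i|\g_i|^2e_i^2,\qquad\text{where}\quad e_i=\prod_{\mu}(y_{\mu}/y_{\mu+1})^{\kappa_{i\mu}/2},$$
see [CKS], [Ka]. We scale the basis so that $V_{\Z}\subset\bigoplus\Z u_i$.

(c) There are finitely many bases of $V_{\Q}$ such that, at each point of the sector, the Hodge inner product is reduced with respect to one of them, say $(b_i)$. In particular $|\langle b_i,b_{i'}\rangle|\le C\|b_i\|^2$ for all $i,i'$, and $\sum|c_i|^2\|b_i\|^2\le C\|\sum c_ib_i\|^2$. See [BKT], Theorem~1.5 and its proof.

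\ms
The operator $N_1$ lowers each $W^{(\mu)}$ by $2$, and $Q(W^{(\mu)}_m,W^{(\mu)}_{m'})=0$ if $m+m'<0$. Therefore
$$\begin{gathered}y_1^{-1}\le e_i\le y_1,\qquad Q(u_i,u_{i'})=0\ \text{ if }e_ie_{i'}<1,\\
N_1u_i\in{\rm span}\{u_{i'}\mid e_{i'}\le e_i/y_1\}.\end{gathered}\leqno(1.4.1)$$
Choose a permutation $i\mapsto i^*$ with $Q(u_i,u_{i^*})\ne0$. Then $\kappa_{i\mu}+\kappa_{i^*\mu}\ge0$ and $\sum_i\kappa_{i\mu}=0$, so
$$e_{i^*}=e_i^{-1}.\leqno(1.4.2)$$
A monodromy invariant vector lies in every $W_0^{(\mu)}$. Thus local sections of $\iota_*V_{\C}$ have locally bounded Hodge norm.

Suppose that $\g=\sum c_ib_i$ is integral and of type $(0,0)$ at a point of the sector. The $c_i$ have bounded denominators, so $|c_i|\le C|c_i|^2$. By (c) we get $|Q(\g,b_{i'})|=|\langle\g,b_{i'}\rangle|\le C\|\g\|^2$ for all $i'$. Hence its coordinates in the basis $(u_i)$ satisfy
$$|\g_i|\le C\,Q(\g,\g).\leqno(1.4.3)$$

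By (a), the Hodge filtration on the sector is definable in the o-minimal structure $\R_{\rm an,exp}$. In a definable family of sets, the number of isolated points is uniformly bounded. Moreover, the members of dimension $\le m$ inside a fixed cube are covered by $C\eta^{-m}$ cubes of side $\eta$, for all $\eta\le1$ and a uniform $C$, see [YC], Chapters 3 and 5.

\ms\nin
{\bf 1.5.~Big classes.}
Let $\theta$ be a real divisor class on a smooth connected projective variety. Suppose that it contains a closed positive $(1,1)$-current which dominates a Hermitian form on some nonempty open set. Then $\theta$ is big, by Boucksom's theorem ([Bo], Theorem~4.7) and the comparison of the analytic and algebraic cones [De]. In particular, for any divisor $A$ and small $\varepsilon>0$, the class $\theta-\varepsilon A$ is represented by an effective real divisor.

\section{Proof of the main theorems}

\nin
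{\bf 2.1.~Construction.}
We keep the notation of (1.2). For a local flat real section $\g$ of $V$, let $s_{\g}$ be its image in the rank $p$ bundle $(V\otimes\mathcal O)/F^0$. Thus $s_{\g}(y)=0$ if and only if $\g\in V_y^+$. Put
$$Z_{\g}=\{y\mid s_{\g}(y)=0\ \text{ and }\ ds_{\g}\text{ is surjective at }y\}.$$
This is a complex manifold of dimension $k$. Fix a nonzero smooth function $w\ge0$ with compact support in $(0,1)$, and write $w(\g)$ for $w(Q(\g,\g))$. Let $\psi$ be a continuous $2k$-form on $Y^*$ with values in the quadratic forms on $V$. We call $\psi$ {\it bounded} if it is bounded for the Hodge metric and a K\"ahler metric of $Y$. For such $\psi$ and $T\ge2$ set
$$\Phi_T(\psi)=T^{-r}\sum_{\g\in T^{-1}V_{\Z}}w(\g)\int_{Z_{\g}}\psi(\g),\leqno(2.1.1)$$
where $T$ is an integer and a partition of unity is understood. By [CDK], the integral Hodge classes of norm at most $T$ form an algebraic variety, finite over $Y^*$. On each of its irreducible components, surjectivity of $ds_{\g}$ holds either nowhere or outside a proper analytic subset. So (2.1.1) is a finite sum $\sum c_Z\int_Z\psi(\g_Z)$, with $c_Z\ge0$ and with pairs $(Z,\g_Z)$ as in Lemma~1.3(ii). We also get an effective real $k$-cycle on $Y$,
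$$\varphi_T=\sum c_Z\,Q(\g_Z,\g_Z)\,g_*[Z].$$

The limit of $\Phi_T$ will be a version with coefficients of the pull-push form of [TT]. Let $\mathbf D$ be the space of oriented negative definite $2p$-planes in $V_{\R}$. The group ${\rm O}(V_{\R})$ acts on it transitively with compact stabilizers. The orthogonal complements form a vector bundle over $\mathbf D$, whose total space maps to $V_{\R}$. Let $d\g$ be the volume form on $V_{\R}$ for which $V_{\Z}$ has covolume one. Pull back $w(\g)(\g\otimes\g)\,d\g$ to this bundle and integrate along the fibers. The result is a closed invariant $2p$-form on $\mathbf D$ with values in $\Sym^2V_{\R}$.

Let $\Phi$ be its pull-back to $Y^*$ under $y\mapsto V_y^-$, where $V_y^-\cong V_{\C}/F_y^0$ has the complex orientation. The regular points of the map $\{(y,\g)\mid\g\in V_y^+\}\to V_{\R}$ are those with $y\in Z_{\g}$. By the theorems of Sard and Fubini, and after fixing a universal sign,
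$$\int_{Y^*}\Phi\wedge\psi=\int_{V_{\R}}w(\g)\Bigl(\int_{Z_{\g}}\psi(\g)\Bigr)d\g\leqno(2.1.2)$$
whenever $\psi$ has compact support in a simply connected open set. The contraction $\varphi=Q(\Phi)$ is a positive $(p,p)$-form. By the definition of integration along the fibers, its density on a complex $p$-plane $\Pi\subset T_yY$ is a positive multiple of
$$\int_{V_y^+}w(\g)\,Q(\g,\g)\,\bigl|\det(ds_{\g}|_{\Pi})\bigr|^2\,d\g.\leqno(2.1.3)$$
So $\varphi|_{\Pi}>0$ as soon as $ds_{\g}|_{\Pi}$ is bijective for one $\g\in V_y^+$.

Since $r\ge3$, the traceless part of $\Sym^2V_{\R}$ is a representation of a semisimple Lie algebra with no trivial summand. Its relative Lie algebra cohomology therefore vanishes ([BW], I.4.1). This is the cohomology of the complex of invariant forms on $\mathbf D$ with these coefficients. Hence
$$\Phi=r^{-1}\varphi\otimes Q^{\vee}+d\Psi,\leqno(2.1.4)$$
where $Q^{\vee}\in\Sym^2V$ is the inverse of $Q$, and $\Psi$ is again the pull-back of an invariant form. Give $Y^*$ a complete metric of Poincar\'e type. It has finite volume and dominates a K\"ahler metric of $Y$. By the distance decreasing property of period maps [Sc], the forms $\Phi$, $\varphi$, $\Psi$ and $d\Psi$ have bounded norm for this metric and the Hodge metric.

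\ms
The next lemma shows that the loci $Z_{\g}$ do not accumulate at the boundary.

\ms\nin
{\bf Lemma~2.2.} {\it In the situation of {\rm(1.4)}, let $\Omega_R$ be the part of the sector where $y_1\ge R$. There are $\varepsilon_R$ tending to $0$ as $R\to\infty$ such that, for $T\ge R\ge2$,
$$\sum_{\g\in V_{\Z},\ Q(\g,\g)\le T^2}\vol(Z_{\g}\cap\Omega_R)\le\varepsilon_R\,T^r,$$
where the volume is Euclidean in the coordinates $t$.}

\ms\nin
{\it Proof.}
Consider the functions
$$\rho=\min(y_1,T),\qquad\ell_i=\max\bigl(1,\min(T/e_i,T^2)\bigr).$$
By (1.4.2) we have $\ell_i\ell_{i^*}=T^2$, so $\prod\ell_i=T^r$. By (1.4.1) we have $\rho^{-1}\le\ell_i/T\le\rho$. Cut the sector into pieces on which the set $I=\{i\mid e_i\le1\}$ is constant, and on which $\rho$ and each $\ell_i$ stay in a dyadic interval. There are at most $C(m+1)^r$ pieces with $2^m\le\rho<2^{m+1}$. Fix a piece $\Omega$, and let $\rho,\ell_i$ now denote the values at one of its points. It is enough to show
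$$\sum_{\g}\vol(Z_{\g}\cap\Omega)\le CT^r/\rho,\leqno(2.2.1)$$
because $\sum_m(m+1)^r2^{-m}$ converges.

Let $J$ run over the $k$-element sets of coordinates, and let $t_J$ be the corresponding projection to $\C^k$. By Wirtinger's formula, $\vol(Z_{\g}\cap\Omega)$ is the sum over $J$ of the integral over $c\in\C^k$ of the number of regular points in the fiber of $t_J|_{Z_{\g}\cap\Omega}$ over $c$. These points are isolated, so their number is uniformly bounded by definability. Therefore
$$\sum_{\g}\vol(Z_{\g}\cap\Omega)\le C\sum_J\int_{t_J(\Omega)}n_J(c)\,dc,$$
where $n_J(c)$ counts the $\g\in V_{\Z}$ with $Q(\g,\g)\le T^2$ which are of type $(0,0)$ at some $t\in\Omega$ with $t_J=c$. For these $\g$, (1.4)(b) and (1.4.3) give
$$|\g_i|\le C\ell_i.\leqno(2.2.2)$$
So $n_J(c)\le CT^r$. If $1\in J$, then $t_J(\Omega)$ has measure at most $Ce^{-\rho}$, which suffices. For $1\notin J$ we will prove $n_J(c)\le CT^r/\rho$.

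Let $V_I$ be the real span of the $u_i$ with $i\in I$. By (1.4.1--2) it contains the image of $N_1$, and its $Q$-orthogonal $U$ is spanned by the $u_i$ with $e_i<1$. So $U$ is isotropic. At any point $t$, it is the graph of an isometry $\lambda$ from a subspace $U^-\subset V^-_t$ into $V_t^+$. For $\xi\in V_t^-$ with orthogonal projection $\xi_0$ to $U^-$, the vector $\xi+\lambda(\xi_0)$ is $Q$-orthogonal to $U$. Thus
$$V_I\to V_t^-\ \text{ has a right inverse of Hodge norm at most }\sqrt2.\leqno(2.2.3)$$

Fix a coset $A$ of $V_I$. Let $M\subset A$ be the set of vectors which are of type $(0,0)$ at some point $t'$ of the sector with $t'_J=c$ and $x_1(t')=0$. These points $t'$ depend on at most $2p-1$ real parameters. By (2.2.3), each of them imposes $2p$ independent conditions on $A$. So $M$ belongs to a fixed definable family, and $\dim M\le|I|-1$.

We claim that every $\g\in A$ counted by $n_J(c)$ is close to $M$: there is $\g'\in M$ with
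$$|\g_i-\g'_i|\le C\ell_i/\rho\qquad(i\in I).\leqno(2.2.4)$$
Let $\g$ be of type $(0,0)$ at $t\in\Omega$ with $t_J=c$. Let $t'$ be obtained from $t$ by replacing $x_1$ with $0$, and put $\g''=\exp(-x_1N_1)\g\in A$. By (1.4.1) we have $\|\g-\g''\|\le CT/y_1$. Hence, for $i\in I$,
$$|\g_i-\g''_i|\le CT/(e_iy_1)\le C\min\bigl(T/(e_i\rho),\,T\bigr)\le C\ell_i/\rho.$$
Next apply (1.4)(a). We have $|t-t'|\le2e^{-2\pi y_1}$, whereas $\exp(\pm\sum z_{\mu}N_{\mu})$, the Hodge metric and its inverse grow at most polynomially in $y_1$. So the Hodge distance from $\g''$ to $F^0_{t'}$ is at most $CTy_1^Ce^{-2\pi y_1}\le CT/y_1^2$. As $\g''$ is real, its component in $V^-_{t'}$ satisfies the same bound. By (2.2.3) we can subtract from $\g''$ a vector of $V_I$ of norm at most $CT/y_1^2$ to get $\g'\in M$. The coordinates of that vector are at most $CT/y_1$, and $\ell_i\ge T$ for $i\in I$. This proves (2.2.4).

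Now divide the $i$-th coordinate by $\ell_i$ for $i\in I$. By (2.2.2), (2.2.4) and the covering bound of (1.4), the vectors of $A$ counted by $n_J(c)$ lie in $C\rho^{|I|-1}$ cubes of side $C/\rho$. Since $\ell_i/\rho\ge1$, each cube contains at most $C\prod_{i\in I}(\ell_i/\rho)$ of them. By (2.2.2), at most $C\prod_{i\notin I}\ell_i$ cosets $A$ occur. Multiplying these bounds gives $n_J(c)\le CT^r/\rho$, as required.

\ms\nin
{\bf Proposition~2.3.} {\it {\rm(i)} For every bounded $\psi$, we have $\Phi_T(\psi)\to\int_{Y^*}\Phi\wedge\psi$ as $T\to\infty$. In particular $\varphi_T\to\varphi$ as currents on $Y$, and the classes of the effective cycles $\Sigma_*\varphi_T$ converge to a class $\theta\in H_{2j}(X,\R)$.

{\rm(ii)} We have $q_{\a}(\theta)=0$ for every $\a\in K^j(X)_{\C}$ of pure type.}

\ms\nin
{\it Proof.}
Suppose first that $\psi$ has compact support in a small polydisk in $Y^*$. The function $\g\mapsto w(\g)\int_{Z_{\g}}\psi(\g)$ on $V_{\R}$ has compact support. It is bounded, by Wirtinger's formula and definability as above. By the implicit function theorem it is continuous at every $\g$ for which all zeros of $s_{\g}$ on the support of $\psi$ are transversal. By Sard's theorem this holds for almost all $\g$. So the function is Riemann integrable, and (2.1.1) is a Riemann sum for (2.1.2).

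For general $\psi$, note that $\|\g\|\le1$ on $Z_{\g}$ whenever $w(\g)\ne0$. By Lemma~2.2, a small neighborhood of the boundary contributes arbitrarily little to $\Phi_T(\psi)$ for all large $T$. The same holds for $\int\Phi\wedge\psi$, whose integrand is integrable. This proves (i).

For (ii), take $a$ as in Lemma~1.3, and put
$$\psi(\g)=Q(\g,a)\wedge Q(\g,\bar a).$$
This form is closed, and it is bounded by (1.4). On each $Z$ occurring in $\Phi_T$, it is a product of two exact smooth forms. So $\Phi_T(\psi)=0$ for all $T$, and $\int\Phi\wedge\psi=0$ by (i). Stokes' theorem holds on a complete manifold for an integrable form with integrable differential [Ga], so $\int d\Psi\wedge\psi=0$. Then (2.1.4) gives
$$\int_{Y^*}\varphi\wedge Q(a,\bar a)=0.$$
By (i) and Lemma~1.3(i), the left-hand side is the limit of $-\int_{\Sigma_*\varphi_T}\a\cup\bar\a$. This proves (ii).

\ms
It remains to show that $\theta$ is sufficiently positive. The next lemma is a special case of the method of [KU], and we include its short proof.

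\ms\nin
{\bf Lemma~2.4.} {\it Let $V'$ be a polarized integral variation of Hodge structure of the types listed in {\rm(1.2)} on a smooth connected algebraic variety $B$, with $h^{1,-1}=\dim B=p$ and rank at least $5$. Assume that its period map is generically immersive and that its connected algebraic monodromy group is ${\rm SO}(V')$. Then the points $b\in B$ at which $ds_{\g}$ is bijective for some $\g\in V_b'^{+}$ are dense in the classical topology.}

\ms\nin
{\it Proof.}
Let $b$ be a point where the period map is immersive and the Mumford--Tate group is ${\rm SO}(V')$. Such points are dense. Take $0\ne\g\in V_b'^+$. The condition $\g\in F^0$ defines an algebraic subvariety of codimension $p$ in the compact dual of the period domain. Suppose that the zero set of $s_{\g}$ has a positive-dimensional component through $b$. Its dimension is larger than expected, so by the Ax--Schanuel theorem ([BT], Theorem~1.1) it lies in a proper weak Mumford--Tate subvariety. The corresponding subdomain contains the Hodge structure at $b$, so it is an orbit of a normal subgroup of ${\rm SO}(V')$. This group is almost simple, so the orbit is a point. That contradicts immersivity at $b$.

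Thus $b$ is an isolated zero of $p$ holomorphic functions of $p$ variables. Consequently $s_{\g'}$ has a zero near $b$ for every real $\g'$ near $\g$. By Sard's theorem this zero is transversal for almost all $\g'$.

\ms
We return to the fibration $f:X\to S$ of the introduction. Let $S^{\circ}$ be a dense Zariski open set over which $f$ is smooth with fibers as described there, and over which the Kodaira--Spencer map has rank $v$.

\ms\nin
{\bf Proposition~2.5.} {\it If $d=3$ and $\dim S=v=k\ge1$, then $K^{k+2}(X)=0$.}

\ms\nin
{\it Proof.}
Here $n=k+3$. Let $L$ be a sufficiently ample line bundle on $X$, and let $P\to S^{\circ}$ be the projective bundle with fibers $\bigl|L|_{X_s}\bigr|$, of dimension $p\ge2$. By adjunction a smooth member $\Sigma_y\subset X_s$ has geometric genus $p$.

For a fixed $s$ and $L$ sufficiently ample, the Kodaira--Spencer map $T_yP\to H^1(T_{\Sigma_y})$ is injective. Indeed, we have $H^1(T_{X_s}\otimes L^{-1})=0$ and $H^0(T_{X_s})=H^0(\Omega^2_{X_s})=0$. So $H^1(T_{X_s})$ injects into $H^1(T_{X_s}|_{\Sigma_y})$, which shows that the kernel is tangent to the fiber of $P$. It is then zero because $H^0(T_{X_s}|_{\Sigma_y})=0$. Green [Gr] proved that the infinitesimal Torelli theorem holds for smooth members of a sufficiently ample linear system. Hence the set $P^{\circ}\subset P$ of smooth members at which the period map is immersive is a dense Zariski open set.

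Let $\pi:\Sigma^{\circ}\to P^{\circ}$ be the universal surface. It is open in a $\mathbf P^{p-1}$-bundle over $f^{-1}(S^{\circ})$, so $\pr:\Sigma^{\circ}\to X$ is a submersion. Let $X^{\circ}\subset\pr(\Sigma^{\circ})$ be a dense Zariski open set of points which are base points of Lefschetz pencils in their fibers. Let $V'\subset V$ be the vanishing cohomology; it contains the part of type $(1,-1)$. The monodromy group of a Lefschetz pencil is that of the complete linear system. By [D2], 4.4.1, it is either finite or Zariski dense in ${\rm O}(V')$, and it is infinite if the linear system meets $P^{\circ}$. Hence the monodromy of $V'$ over $\pr^{-1}(x)$ is Zariski dense in ${\rm O}(V')$ for every $x\in X^{\circ}$.

Let $x\in X^{\circ}$, $(y,x)\in\Sigma^{\circ}$ and $\g\in V_y^+$. Call $(y,\g)$ a {\it sheet} through $x$ if $y\in Z_{\g}$ and $\pr$ restricts to an immersion of $\pi^{-1}(Z_{\g})$ at $(y,x)$. The image is then a germ of a smooth hypersurface in $X$. For $0\ne\xi\in T_xX$, let $\Pi_{\xi}\subset T_{(y,x)}\Sigma^{\circ}$ be the inverse image of $\C\xi$. It has dimension $p$. Since the tangent space of a sheet is the kernel of $ds_{\g}\circ d\pi$,
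$$\begin{gathered}ds_{\g}\circ d\pi\text{ is bijective on }\Pi_{\xi}\ \text{ if and only if}\\ (y,\g)\text{ is a sheet through $x$ not tangent to $\xi$.}\end{gathered}\leqno(2.5.1)$$

We claim that some point of $X^{\circ}$ lies on $n$ sheets with linearly independent conormals. Let $c$ be the largest number of sheets with independent conormals through one point, and suppose $c<n$. Choose such sheets $(y_i,\g_i)$. They meet transversally, so after a small perturbation we may assume that the $\g_i$ are rational. By [CDK] the $Z_{\g_i}$ are then germs of algebraic varieties. The fiber product of the $\pi^{-1}(Z_{\g_i})$ over $X$ is thus a smooth algebraic germ of dimension $n-c>0$, immersed in $X$. So there is a smooth irreducible locally closed algebraic curve $\Gamma\subset X^{\circ}$ with a nonempty open piece $\Gamma_0$ lying on all $c$ sheets, along which their conormals remain independent. (If $c=0$, take any curve.) By the maximality of $c$, every sheet through a point of $\Gamma_0$ is tangent to $\Gamma$.

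The variety $B=\pr^{-1}(\Gamma)$ is smooth and connected of dimension $p$. Its tangent spaces are the $\Pi_{\xi}$ with $\xi$ tangent to $\Gamma$. The map $\pi|_B$ is generically finite onto its image, so the period map of $V'|_B$ is generically immersive, and Lemma~2.4 applies. By (2.5.1) it gives a sheet through a point of $\Gamma_0$ which is not tangent to $\Gamma$. This contradiction proves the claim.

Now let $Y^*\to P^{\circ}$ be a connected finite \'etale cover trivializing $V_{\Z}/3V_{\Z}$, so that all local monodromies are unipotent. Choose a normal crossing compactification $Y$ on which the map to the Hilbert scheme of $X$ extends. This gives a family as in (1.2), and the class $\theta$ of Proposition~2.3 is a divisor class on $X$.

Take $x$ and $n$ sheets $(y_i,\g_i)$ as in the claim, and lift the $y_i$ to $Y^*$. Let $0\le\chi\le1$ be a smooth function with compact support in $\pi^{-1}(Y^*)$, equal to $1$ at the points $(y_i,x)$. Then $\Theta_0=\pr_*(\chi\,\pi^*\varphi)$ is a smooth semipositive $(1,1)$-form on $X$. Every $0\ne\xi\in T_xX$ is transversal to one of the sheets, so $\Theta_0$ is positive definite at $x$ by (2.5.1) and (2.1.3). As currents,
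$$\Sigma_*\varphi_T\ \ge\ \pr_*(\chi\,\pi^*\varphi_T),$$
and the right-hand side tends to $\Theta_0$ by Proposition~2.3(i). The currents on the left have bounded mass. A limit of a subsequence is a closed positive current in the class $\theta$ which dominates $\Theta_0$. By (1.5), $\theta-\varepsilon h$ is effective for some $\varepsilon>0$. For $\a\in K^{k+2}(X)_{\C}$ of pure type, Proposition~2.3(ii) and (1.1.1) give
$$0=q_{\a}(\theta)\ge\varepsilon\,q_{\a}(h).$$
Hence $\a=0$ by (1.1.1), and the proposition follows.

\ms\nin
{\bf Proposition~2.6.} {\it If $d=2$ and $\dim S=v=k+1\ge2$, then $K^{k+2}(X)$ restricts to zero on $f^{-1}(A)$ for a general very ample divisor $A\subset S$.}

\ms\nin
{\it Proof.}
We use the fibers of $f$ themselves, so $p=1$. Choose a finite \'etale cover $Y^*\to S^{\circ}$ and a compactification $Y$ as before, with a morphism $\sigma:Y\to S$. By the local Torelli theorem and (2.1.3), the $(1,1)$-form $\varphi$ is positive definite on $Y^*$. By Proposition~2.3(i) and (1.5), its class on $Y$ is big, so $[\varphi]-\varepsilon\sigma^*A$ is effective for some $\varepsilon>0$. Applying $\Sigma_*$, we find that $\theta-\varepsilon(\deg\sigma)f^{-1}(A)$ is effective. So $q_{\a}(f^{-1}(A))=0$ for all $\a\in K^{k+2}(X)_{\C}$ of pure type. Since $f^{-1}(A)$ is smooth, the assertion follows from (1.1).

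\ms\nin
{\bf 2.7.~Proof of Theorem~2.}
The map $f^*$ is injective and takes $K^j(S)$ into $K^j(X)$. By duality we must show that every $\a\in K^j(X)$ lies in $f^*K^j(S)$.

Put $k=j-2$. The hypothesis means that $v\ge k$ if $d=3$, and $v\ge k+1$ if $d=2$. Let $S_m\subset S$ be a general complete intersection of very ample divisors, of dimension $m\ge1$. Then $f^{-1}(S_m)$ is smooth and connected, and the family over $S_m$ has $\min(m,v)$ moduli. Apply Proposition~2.5 over $S_k$ if $d=3$, and Proposition~2.6 over $S_{k+1}$ if $d=2$. In both cases $\a$ vanishes on $f^{-1}(S_k)$.

Deligne's decomposition $Rf_*\Q\cong\bigoplus_mR^mf_*\Q[-m]$ over $S^{\circ}$ gives
$$H^j(f^{-1}(S^{\circ}))\cong\bigoplus_mH^{j-m}(S^{\circ},R^mf_*\Q),$$
compatibly with restriction to $S^{\circ}\cap S_k$. By the Lefschetz theorem for general sections of a smooth quasi-projective variety [GM], this restriction is injective on the summands with $j-m\le k$, that is, with $m\ge2$. Moreover $R^1f_*\Q=0$ on $S^{\circ}$. So $\a|_{f^{-1}(S^{\circ})}$ is a pull-back from $S^{\circ}$.

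Let $\delta$ be the degree of $h^d$ on a general fiber, and put $\beta=\delta^{-1}f_*(h^d\cup\a)$. By (1.1) we have $\beta\in K^j(S)$. The class $\a-f^*\beta$ lies in $K^j(X)$ and vanishes on $f^{-1}(S^{\circ})$. It is zero by (1.1.2), and Theorem~2 is proved.

\ms\nin
{\bf 2.8.~Proof of Theorem~1.}
Let $z\in H_4(X)$ be a Hodge class. By hypothesis $f_*z$ is algebraic, and hence so is $z_0=\delta^{-1}h^d\cap f^*f_*z$. Since $f_*(z-z_0)=0$, Theorem~2 for $j=4$ shows that $z-z_0$ vanishes in $G_4(X)$. So it lies in the image of $\bigoplus H_4(W_i)$ for finitely many smooth projective $W_i$ of dimension at most $3$. By the semisimplicity of polarizable Hodge structures, it is the image of a Hodge class. Hodge classes on the $W_i$ are algebraic by the Lefschetz theorems, so $z$ is algebraic.

\ms\nin
{\bf 2.9.~Proof of Theorem~3.}
Let $H'\subset H^4(X)$ be the kernel of $\a\mapsto f_*(h^d\cup\a)$. The decomposition $H^4(X)=H'\oplus f^*H^4(S)$ is given by an algebraic projector, and $H'\cap K^4(X)=0$ by Theorem~2. Hence pull-back gives an injection $H'\to\bigoplus H^4(W_i)$ for finitely many smooth projective $W_i$ of dimension at most $3$. The image of a Hodge class $\zeta\in H'$ is algebraic. Andr\'e's category of motives is semisimple abelian [An], so this injection has a motivated left inverse. Thus $\zeta$ is motivated. If $\zeta\ne0$, its image on some $W_i$ is a nonzero Hodge class, and it has nonzero degree on a surface in $W_i$.

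Now let $\nu$ be as in the theorem. Its class $[\nu]$ is a Hodge class of type $(0,0)$, see [Sa2]. By the decomposition theorem for Hodge modules [Sa1], the mixed Hodge structure $H^1(S^*,R^3f_*\Q(2))$ is a direct summand of $H^4(f^{-1}(S^*),\Q(2))$. The part of weight zero of the latter is the image of $H^4(X,\Q(2))$. So $[\nu]$ is induced by a Hodge class $\zeta$ on $X$. Subtracting a pull-back from $S$ does not change the induced class, so we may take $\zeta\in H'$. The first part of the proof now applies.

\section{Remarks about the remaining degrees}

\nin
{\bf Remark~3.1.}
Theorem~2 fails for $j=v+d$. Take $v=\dim S$, so that $j=n$. After a sufficiently ramified base change, $X$ has a nonzero holomorphic $n$-form. Then $G_n(X)\ne0$, whereas $G_n(S)=0$. For the same reason the argument says nothing about $H^4$ of a fourfold fibered in Calabi--Yau threefolds over a curve, such as the families of mirror quintic type considered in [SS]. Proposition~2.3 treats all Hodge types alike, and on these fourfolds a proof would have to distinguish Hodge classes from holomorphic $4$-forms.

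\ms\nin
{\bf Remark~3.2.}
Let $X$ satisfy the hypotheses of Theorem~1. The Hodge classes in $H^4(X)$ and in $H_4(X)$ are in perfect duality, and the latter are algebraic. So the former are algebraic if and only if no nonzero algebraic class in $H_4(X)$ is orthogonal to all cycles of codimension two. In other words, the Hodge conjecture for $H^4(X)$ is equivalent to the agreement of homological and numerical equivalence for two-cycles on $X$. For the fivefolds of the Corollary, this is the only part of the usual Hodge conjecture left open.

\end{document}
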